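\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,fullpage}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{prop}[lemma]{Proposition}
\newtheorem{cor}[lemma]{Corollary}
\theoremstyle{remark}
\newtheorem{defn}[lemma]{Definition}
\newtheorem{example}[lemma]{Example}
\newtheorem{remark}[lemma]{Remark}

\newcommand{\kk}{\Bbbk}
\newcommand{\PP}{\mathbb P}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\RR}{\mathbb R}
\newcommand{\cO}{\mathcal O}
\newcommand{\cA}{\mathcal A}
\newcommand{\cE}{\mathcal E}
\newcommand{\cV}{\mathcal V}
\newcommand{\FF}{\mathbf F}
\newcommand{\xx}{\mathbf x}
\newcommand{\yy}{\mathbf y}
\newcommand{\uu}{\mathbf u}
\newcommand{\BB}{\mathrm B}
\newcommand{\LL}{\mathrm L}
\newcommand{\Birr}{\mathrm B^{\mathrm{irr}}}
\newcommand{\Cvb}{\mathrm C_{\mathrm{vb}}}
\newcommand{\Db}{\mathrm D^b}
\newcommand{\Tor}{\operatorname{Tor}}
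\newcommand{\gr}{\operatorname{gr}}
\newcommand{\pc}[1]{\langle #1\rangle}
\newcommand{\defi}[1]{\textsf{#1}}

\title{Universality and undecidability in multigraded Boij--S\"oderberg theory}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that, for every $n$, the cone of rank functions of arrangements of $n$ subspaces is a linear section of the cone of bigraded Betti tables over the Cox ring of $\PP^1\times\PP^1$. Consequently, no algorithm decides whether some multiple of a given table is a Betti table over this ring, and even the closure of the cone depends on the characteristic.

We derive similar theorems for free complexes with irrelevant homology, and for cohomology tables of vector bundles, on certain toric varieties. We also answer a question of Eisenbud and Erman by showing that the duality between Betti tables and cohomology tables fails on $\PP^1\times\PP^1$.
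\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section*{Introduction}

The Betti table of a graded module over a polynomial ring becomes a tractable invariant when it is considered up to scalar multiple. By work of Boij and S\"oderberg, of Eisenbud, Fl{\o}ystad and Weyman, and of Eisenbud and Schreyer \cite{BS1,BS2,EFW,ES1}, these tables span a simplicial fan whose rays come from pure resolutions. This cone is independent of the field, a greedy algorithm decides membership in it, and its facets come from a pairing with cohomology tables of sheaves. It has been a basic problem to find the corresponding theory for multigraded rings and toric varieties. In this paper we show that no comparable classification exists, even for the Cox ring of $\PP^1\times\PP^1$.

The theory extends well to other $\mathbb N$-graded rings \cite{EE,IMW}, but the multigraded results have been partial. Fl{\o}ystad \cite{F} studied the linear span of the finely graded Betti tables of artinian modules that are pure in total degree, and Boij and Fl{\o}ystad \cite{BF} described their cone in two variables. Eisenbud and Schreyer \cite{ES2} made a conjecture about bundles with natural cohomology on $\PP^1\times\PP^1$, which was taken up by Solis \cite{S}. Eisenbud and Erman \cite{EE} proposed a general framework. They constructed a pairing between Betti tables and cohomology tables on every projective toric variety, and asked whether it is a duality, even for $\PP^1\times\PP^1$.

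In Part I we encode an arbitrary subspace arrangement in a bigraded module in four variables (\S\ref{sec:construction}). We then recover an arrangement from any module with the same Betti table (\S\ref{sec:rigidity}--\ref{sec:proof}) and draw the consequences (\S\ref{sec:consequences}).

In Part II we turn to the framework of \cite{EE}. We answer the duality question (\S\ref{sec:duality}), and we carry the results of Part I over to complexes and to cohomology tables (\S\ref{sec:toric}).

\subsection*{The Cone of Bigraded Betti Tables}
Let $\kk$ be a field, and let $R=\kk[x_0,x_1,y_0,y_1]$, with $\deg x_i=(1,0)$ and $\deg y_i=(0,1)$. The \defi{Betti table} $\beta(M)$ of a finitely generated bigraded $R$-module has entries $\beta_{i,d}(M)=\dim\Tor_i(M,\kk)_d$. Let $\BB(R)\subseteq\bigoplus_{i\in\ZZ,\,d\in\ZZ^2}\RR$ be the cone of nonnegative rational multiples of Betti tables. Its \defi{closure} $\overline{\BB}(R)$ consists of the limits of those sequences in $\BB(R)$ that are supported in a finite set of positions.

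The \defi{rank function} of an arrangement of subspaces $E_1,\dots,E_n$ of a finite dimensional $\kk$-vector space is
\[
r(J)=\dim\sum_{i\in J}E_i,\qquad J\subseteq[n]=\{1,\dots,n\}.
\]
Let $\mathrm U_n$ be the space of all real functions on the subsets of $[n]$ that vanish on $\emptyset$. Let $\LL_n(\kk)\subseteq\mathrm U_n$ be the cone of nonnegative rational multiples of rank functions \cite{Kinser}, and let $\overline{\LL}_n(\kk)$ be its closure. Our main result is that the single cone $\BB(R)$ contains all of these cones.

\begin{theorem}[Universality Theorem]\label{thm:main}
For each $n\geq1$ there is an injective linear map $r\mapsto\beta(r)$ from $\mathrm U_n$ to the space of tables, with integer coefficients computable from $n$, such that for every field $\kk$:
\begin{enumerate}
\item $\beta(r)$ is the Betti table of an $R$-module if and only if $r$ is the rank function of an arrangement over $\kk$. Such a module has finite length.
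\item $\beta(r)\in\BB(R)$ if and only if $r\in\LL_n(\kk)$.
\item $\beta(r)\in\overline{\BB}(R)$ if and only if $r\in\overline{\LL}_n(\kk)$.
\end{enumerate}
\end{theorem}

The statement is in the spirit of Mn\"ev's universality theorem and Vakil's Murphy's law \cite{V}. The difficulty here is that the ring is fixed, and that the encoding has to survive arbitrary scalar multiples of the table. In the standard graded case, passing to multiples removes every pathology of this kind.

K\"uhne and Yashfe \cite{KY1,KY2} proved that membership in the cones of rank functions is undecidable. This gives the first two parts of the following corollary.

\begin{cor}\label{cor:main}
\begin{enumerate}
\item For every field $\kk$, there is no algorithm that decides whether a given integer table has a positive multiple that is the Betti table of an $R$-module. The same holds over the Cox ring of any product of two or more positive dimensional projective spaces.
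\item If $\kk$ has characteristic zero, membership in $\overline{\BB}(R)$ is also undecidable.
\item If two fields have different characteristics, then neither of the two closed cones $\overline{\BB}(R)$ contains the other.
\end{enumerate}
\end{cor}

\begin{example}
Let $r$ be the rank function of the seven points of the Fano plane. In characteristic $2$, the table $\beta(r)$ is the Betti table of a module of finite length. In any other characteristic, it is not even a limit of rational multiples of Betti tables.
\end{example}

\subsection*{The Failure of Duality}
For a smooth projective toric variety $X$, let $\Birr(X)$ be the rational cone spanned by the Betti tables of bounded minimal free complexes over the Cox ring that have \defi{irrelevant homology}, that is, that become exact on $X$. Eisenbud and Erman suggested that this cone might behave better than the cone of resolutions. A table $v$ pairs with the cohomology table $\gamma(\cE)$ of a complex $\cE\in\Db(X)$ by the formula
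\[
(v\cdot\gamma(\cE))_{i,d}=\sum_{p-q=i}v_{p,d}\,h^q(\cE(-d)).
\]
Take $X=\PP^1\times\PP^1$. They proved that if $v\in\Birr(X)$, then $v\cdot\gamma(\cE)$ lies in the cone $\BB^1(C)$ of Betti tables of generically exact free complexes over the bigraded ring $C=\kk[t_1,t_2]$ \cite[\S11]{EE}. On projective space, the converse of the corresponding statement is their duality theorem \cite[Theorem~0.2]{EE}. On $\PP^1\times\PP^1$ the converse is false.

\begin{theorem}\label{thm:duality}
Let $v$ be the table of the graded free modules
\[
R(1,0)\oplus R(0,2)^3,\qquad R(0,1)^4\oplus R(0,-1)^4,\qquad R(-1,0)\oplus R(0,-2)^3,
\]
placed in homological degrees $0,1,2$. Then $v\cdot\gamma(\cE)\in\BB^1(C)$ for every $\cE\in\Db(\PP^1\times\PP^1)$, but $v$ is not in the closure of $\Birr(\PP^1\times\PP^1)$.
\end{theorem}

\subsection*{Other Toric Varieties}
One might hope to repair the duality by adding more inequalities. On a general toric variety no computable list of inequalities will do, because the cones on both sides of the pairing can be universal. Write $\Cvb(Y)\subseteq\mathrm C^0(Y)$ for the rational cones spanned by the multigraded cohomology tables of vector bundles on $Y$ and of objects of $\Db(Y)$.

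\begin{theorem}\label{thm:toric}
There are smooth projective toric varieties $X$ and $Y$, of dimensions $5$ and $10$, and for each $n$ computable linear maps $\beta_X$ and $\gamma_Y$ on $\mathrm U_n$, such that
\[
r\in\LL_n(\kk)\iff\beta_X(r)\in\Birr(X)\iff\gamma_Y(r)\in\Cvb(Y)\iff\gamma_Y(r)\in\mathrm C^0(Y).
\]
In particular, membership in each of these three cones is undecidable.
\end{theorem}

For the last two cones, the input is a rational linear combination of the tables of explicitly given bundles. We do not know whether $X$ and $Y$ can be replaced by $\PP^1\times\PP^1$.

\section*{\underline{Part I: Betti Tables of Bigraded Modules}}

\section{Notation}\label{sec:notation}
We order $\ZZ^2$ termwise. The degree $(a,b)$ lies in \defi{column} $a$ and \defi{row} $b$. If $W$ is a subspace of a module, we write $\xx W=x_0W+x_1W$ and $\yy W=y_0W+y_1W$. Unadorned tensor products are over $\kk$.

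To treat the cone and its closure together, in \S\ref{sec:rigidity}--\ref{sec:proof} we let $\cV$ be one of the following categories.
\begin{enumerate}
\item[(I)] The category of finite dimensional $\kk$-vector spaces.
\item[(II)] Fix positive integers $N_1,N_2,\dots$ and a nonprincipal ultrafilter $\omega$. Consider the sequences $(V_\nu)$ of vector spaces with $\dim V_\nu=O(N_\nu)$, and set $\dim(V_\nu)_\nu=\lim_\omega(\dim V_\nu)/N_\nu$. Let $\cV$ be the Serre quotient by the sequences of dimension zero.
\end{enumerate}
The second is a form of the usual rank ultraproduct. In both cases $\cV$ is a $\kk$-linear abelian category in which short exact sequences split, and $\dim$ is additive and is positive on nonzero objects. We call its objects \defi{spaces}. A \defi{module in $\cV$} is a family of spaces $M_d$ with commuting actions of the variables. A free module is a finite sum $\bigoplus R(-d)\otimes P_d$, and $\dim P_d$ is its \defi{multiplicity} in degree $d$. Case (I) suffices for all statements that do not mention closures.

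\section{From arrangements to modules}\label{sec:construction}
In this section we define $\beta(r)$. Fix $n$ and set $s=n+1$. Choose a word $w_1\cdots w_\ell$ in the alphabet $[s]$ such that:
\begin{itemize}
\item $w_t=t$ for $t\leq n$, and $w_\ell=s$. We call these $s$ positions \defi{outer}, and the others \defi{inner}.
\item For each $J\subseteq[n]$, some block of consecutive inner positions has $J\cup\{s\}$ as its set of letters.
\end{itemize}
Set
\[
z=2s+6\ell+4,\qquad h_i=2z-2i\quad(1\leq i\leq s).
\]
Note that $z\geq4s$ and $h_i\geq z+2$.

For $1\leq i\leq s$, let $G_i$ be the $R$-module with a generator $e$ of degree $(0,0)$, generators $p_0,\dots,p_{h_i}$ of degree $(2i,-1)$, and the following $h_i+2$ relations of degree $(2i,0)$:
\begin{equation}\label{eq:Gi}
y_1p_0=x_0^{2i}e,\qquad y_0p_{t-1}=y_1p_t\quad(1\leq t\leq h_i),\qquad y_0p_{h_i}=x_1^{2i}e.
\end{equation}
Setting $e=0$ gives the standard presentation of the $\kk[y_0,y_1]$-module
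\[
T_i=\bigoplus_{b=-1}^{h_i-1}(T_i)_b,\qquad (T_i)_b=(\kk[y_0,y_1]_{h_i-1-b})^*.
\]
Since $\dim(T_i)_b=h_i-b$, a count shows that this presentation is injective in degrees $b\leq h_i$. Put
\[
L_0=R,\qquad L_i=\kk[x_0,x_1](-2i)\otimes T_i .
\]
Then $0\to L_0\xrightarrow{e}G_i\to L_i\to0$ is exact in the rows $b\leq h_i$.

Now let $E_1,\dots,E_n$ be an arrangement with rank function $r$. Set
\[
U_i=E_i\quad(1\leq i\leq n),\qquad U_s=\ker\Bigl(\bigoplus_{i=1}^nE_i\to\sum_{i=1}^nE_i\Bigr),\qquad U_0=\bigoplus_{i=1}^sU_i.
\]
Let $\Delta=\{(u,u):u\in U_s\}\subseteq\bigl(\bigoplus E_i\bigr)\oplus U_s=U_0$. The dimensions $m_j=\dim U_j$ are linear forms in $r$:
\[
m_i=r(\{i\})\quad(1\leq i\leq n),\qquad m_s=\sum_{i=1}^nm_i-r([n]),\qquad m_0=\sum_{i=1}^sm_i.
\]
For $J\subseteq[n]$ we have
\begin{equation}\label{eq:Delta}
\dim\Bigl(\Delta+\sum_{i\in J}U_i\Bigr)=m_s+\sum_{i\in J}m_i,\qquad
\dim\Bigl(\Delta+U_s+\sum_{i\in J}U_i\Bigr)=2m_s+r(J).
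\end{equation}

Our module will be a quotient of $G=\bigoplus_{i=1}^sG_i\otimes U_i$. We identify $G_{(0,0)}$ with $U_0$. The new relations lie in two sets of degrees.

\begin{defn}
The \defi{corners} are the degrees
\[
(0,2z),\qquad(2i-1,h_i)\quad(1\leq i\leq s),\qquad(2s+1,z),\qquad(z,-1).
\]
The \defi{marks} are the following degrees, where $1\leq t\leq\ell$. To each we attach a submodule of $G$.
\begin{align*}
c_t&=(2s+6t,\ 6(\ell+1-t)),&N(c_t)&=R\,U_{w_t},\\
c'_t&=c_t+(2,2),&N(c'_t)&=G_{w_t}\otimes U_{w_t},\\
c_*&=(2s+6n+4,\ 10),&N(c_*)&=R\,\Delta.
\end{align*}
We define $M(E)=G/K$, where $K$ is generated by the spaces $G_\tau$ for all corners $\tau$ and the spaces $N(c)_c$ for all marks $c$.
\end{defn}

The marks have even coordinates, no two share a row or a column, and all lie between $(2s+6,6)$ and $(z-2,z-2)$. The only order relations among them are
\begin{equation}\label{eq:order}
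c_t<c'_t\ \text{ for all }t,\qquad c_*<c_t<c'_t\ \text{ for inner }t.
\end{equation}

Let $d\in\ZZ^2$. For $1\leq i\leq s$, put $\mu_i(d)=m_i$ if $c'_t\leq d$ for some $t$ with $w_t=i$, and $\mu_i(d)=0$ otherwise. Let $\mu_0(d)$ be the dimension of the subspace of $U_0$ spanned by the $U_{w_t}$ with $c_t\leq d$, together with $\Delta$ if $c_*\leq d$. By \eqref{eq:Delta}, each $\mu_j(d)$ is a linear form in $r$. Thus $m_j$ and $\mu_j(d)$ are defined for all $r\in\mathrm U_n$.

\begin{prop}\label{prop:table}
There is an injective linear map $r\mapsto\beta(r)$ on $\mathrm U_n$, with computable integer coefficients that do not depend on $\kk$, such that $\beta(M(E))=\beta(r)$ whenever $E$ has rank function $r$. For every $r\in\mathrm U_n$:
\begin{enumerate}
\item $\beta_0(r)$ is $m_0$ in degree $(0,0)$, is $(h_i+1)m_i$ in degree $(2i,-1)$ for $1\leq i\leq s$, and vanishes elsewhere.
\item $\beta_1(r)$ is $(h_i+2)m_i$ in degree $(2i,0)$ for $1\leq i\leq s$, and is otherwise supported on the marks and corners.
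\item The Hilbert function $\eta_r$ determined by $\beta(r)$ vanishes in every degree that is $\geq$ a corner, and
\[
\eta_r(d)=\sum_{j=0}^s(m_j-\mu_j(d))\dim(L_j)_d\qquad\text{for }d\leq(z-1,z-1).
\]
\end{enumerate}
\end{prop}

\begin{proof}
Write $M=M(E)$. Outside column $0$, the module $G_i/\xx G_i$ is $T_i$, placed in column $2i$. The module $G_i/\yy G_i$ vanishes above row $0$, and its row $0$ is $\kk[x_0,x_1]/(x_0^{2i},x_1^{2i})$, which vanishes in degree $z$. Multiplying first by $\yy$ and then by $\xx$, we see that $G_\tau$ generates all of $G_{\geq\tau}$ for each corner $\tau$. Hence $M$ vanishes in these degrees, and it has finite length. In every other degree, the sequences $0\to L_0\to G_i\to L_i\to0$ are exact and give the formula in (3) for $\dim M_d$. Assertions (1) and (2) for $\beta(M)$ follow from the presentation of $M$.

It remains to show that each $\beta_{i,d}(M)$ is a linear form in $r$ that does not depend on $\kk$. We compute with the Koszul complex, whose degree $d$ strand involves only the degrees between $d-(2,2)$ and $d$.

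Suppose first that no mark is $\leq d$. Then $\beta_{i,d}(M)=\sum_{j\geq1}m_j\beta_{i,d}(\overline G_j)$, where $\overline G_j$ is the quotient of $G_j$ by its components at the corners. The square matrix \eqref{eq:Gi} for $G_j$ has determinant $\pm f$, where $f=x_0^{2j}y_0^{h_j+1}-x_1^{2j}y_1^{h_j+1}$. So the variables are nonzerodivisors on $G_j$, and $G_j$ embeds in its localization $\kk[x_0^{\pm1},x_1^{\pm1},y_0^{\pm1},y_1^{\pm1}]/(f)$. This ring is a group algebra, and the image is spanned by group elements. When graded by this group, the Koszul complex of $\overline G_j$ splits into relative chain complexes of pairs of simplicial complexes on four vertices. These have torsion-free integral homology, so $\beta(\overline G_j)$ is independent of $\kk$.

Now suppose that some mark is $\leq d$. Write $d=c+\epsilon$, with $c\in(2\ZZ)^2$ and $\epsilon\in\{0,1\}^2$. We may assume $c\leq(z,z)$, since otherwise the strand is zero. In degrees $d'\geq(2s+4,4)$, the module $M$ has a filtration whose $j$th factor has components $(L_j)_{d'}\otimes(U_j/A_j(d'))$. Here $A_j(d')$ is the sum of the subspaces of $U_j$ contributed by the marks and corners $\leq d'$, and it is constant on each square $c'+\{0,1\}^2$ with $c'\in(2\ZZ)^2$.

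The degree $d$ Koszul strand of $L_j$ is the tensor product of two short exact sequences of vector spaces, one for $\xx$ and one for $\yy$. Split each sequence into two isomorphisms. In each sequence, exactly one of the two isomorphisms passes from one square to the next. The strand of the $j$th factor is therefore a sum of contractible complexes and of copies of
\[
\frac{U_j}{A_j(c)}\longleftarrow\frac{U_j}{A_j(c-(2,0))}\oplus\frac{U_j}{A_j(c-(0,2))}\longleftarrow\frac{U_j}{A_j(c-(2,2))},
\]
with the left term in homological degree $|\epsilon|=\epsilon_1+\epsilon_2$. If $c$ is a mark, the last three denominators coincide, and the only homology is in the middle. If $c$ is not a mark, then $A_j(c)$ is the sum of the two middle denominators, and the only homology is on the right. Thus $\beta_{i,d}(M)$ can be nonzero only for $i=|\epsilon|+1$ in the first case, and only for $i=|\epsilon|+2$ in the second. It is therefore determined linearly by the Hilbert function of $M$, and hence by $r$.

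For $\emptyset\neq I\subseteq[n]$, take $E_i=\kk$ for $i\in I$ and $E_i=0$ otherwise, as subspaces of $\kk$. By M\"obius inversion, the resulting rank functions form a basis of $\mathrm U_n$. So $\beta$ can be computed from finitely many resolutions, and (1)--(3) extend to all $r$ by linearity. Finally, (1), (3) and \eqref{eq:Delta} recover $r(J)$ from $\beta(r)$, using the block with letters $J\cup\{s\}$. Hence $\beta$ is injective.
\end{proof}

\section{Rigidity from minimal growth}\label{sec:rigidity}
An arbitrary module with Betti table $\beta(r)$ has relations at the marks, but the table does not say what these relations are. We will identify them by showing that they grow as slowly as possible.

Consider a Kronecker module $P=(P_0\rightrightarrows P_1)$, with operators $u_0,u_1$, of one of the forms
\[
\kk[u_0,u_1]_{p-1}\rightrightarrows\kk[u_0,u_1]_p\quad(p\geq1),\qquad
(\kk[u_0,u_1]_{p-1})^*\rightrightarrows(\kk[u_0,u_1]_{p-2})^*\quad(p\geq2).
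\]
Its \defi{growth rate} $g(P)=\dim P_1/\dim P_0$ is $1+1/p$ or $1-1/p$, respectively. Its only endomorphisms are scalars. The next lemma expresses the familiar fact that $P$ is stable in the sense of King \cite{King}. We give a proof that is valid in $\cV$.

\begin{lemma}\label{lem:growth}
Let $U$ be a space, let $W\subseteq P_0\otimes U$, and write $\uu W=u_0W+u_1W$. Then $\dim\uu W\geq g(P)\dim W$, and equality implies that $W=P_0\otimes U'$ for a subspace $U'\subseteq U$. If $g(P)<g(P')$, then every homomorphism $P\otimes U\to P'\otimes U''$ is zero.
\end{lemma}

\begin{proof}
Order the monomial bases of $P_0$ and $P_1$ by the exponent of $u_1$, and let $W_1,\dots,W_p\subseteq U$ be the spaces of leading coefficients of $W$. The spaces of leading coefficients of $\uu W$ contain the sums $W_t+W_{t+1}$. Here $0\leq t\leq p$ in the first case, with $W_0=W_{p+1}=0$, and $1\leq t\leq p-1$ in the second. Hence
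\[
\dim\uu W\geq\dim W+\max_t\dim W_t,\qquad\text{respectively}\qquad\dim\uu W\geq\dim W-\min_t\dim W_t .
\]
This gives the inequality. If equality holds, then all the spaces of leading coefficients of $W$ and of $\uu W$ equal one subspace $U^\circ$. After choosing a complement $Q$ of $U^\circ$, the pair $(W,\uu W)$ is the graph of a homomorphism $P\otimes U^\circ\to P\otimes Q$. Such homomorphisms form the vector space $\operatorname{End}(P)\otimes\operatorname{Hom}(U^\circ,Q)=\operatorname{Hom}(U^\circ,Q)$, so $W$ has the stated form.

For the last claim, let $(I_0,I_1)$ be the image. The inequality applied to the kernel gives $\dim I_1\leq g(P)\dim I_0$. Applied to the image, it gives $\dim I_1\geq g(P')\dim I_0$. So $I_0=I_1=0$.
\end{proof}

For the rest of this section, fix $c=(a,b)$ with $(2s,0)\leq c\leq(z-1,z-1)$, and restrict all modules to the rectangle of degrees $[c,(z,z)]$. Put $q_j=a-2j+1\geq1$ and $D=2z-a-b-1\geq1$. At $c$, the growth rates of $L_j$ under $\xx$ and under $\yy$ are
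\begin{equation}\label{eq:rates}
\xi_j=1+\frac1{q_j},\qquad
\zeta_j=\begin{cases}1+1/(b+1)&\text{if }j=0,\\ 1-1/(q_j+D)&\text{if }j\geq1.\end{cases}
\end{equation}
Since $\zeta_0>\dots>\zeta_s$ in every row, Lemma~\ref{lem:growth} shows that
\begin{equation}\label{eq:hom}
\operatorname{Hom}(L_j\otimes U,\,L_i\otimes U')=0\qquad\text{for }i<j.
\end{equation}

Let $G$ be any module in $\cV$ with a filtration $0=G^{-1}\subseteq G^0\subseteq\dots\subseteq G^s=G$ such that $\gr_jG=G^j/G^{j-1}=L_j\otimes U_j$ for some spaces $U_j$.

\begin{defn}
A submodule $A\subseteq G$ is \defi{constant} if, for the induced filtration, there are subspaces $A\pc j\subseteq U_j$ with $\gr_jA=L_j\otimes A\pc j$ for all $j$.
\end{defn}

\begin{lemma}\label{lem:lattice}
If $A$ and $B$ are constant, then so are $A+B$ and $A\cap B$. Moreover, $(A+B)\pc j=A\pc j+B\pc j$ and $(A\cap B)\pc j=A\pc j\cap B\pc j$.
\end{lemma}

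\begin{proof}
We prove this for $A^j=A\cap G^j$ and $B^j=B\cap G^j$ by induction on $j$. The snake lemma for $A^j\oplus B^j\to G^j$ has the connecting map
\[
L_j\otimes(A\pc j\cap B\pc j)\longrightarrow G^{j-1}/(A^{j-1}+B^{j-1}).
\]
By induction, the target is filtered by modules $L_i\otimes Q_i$ with $i<j$. So the map is zero by \eqref{eq:hom}. Thus $A^j\cap B^j$ maps onto its source, and $(A^j+B^j)\cap G^{j-1}=A^{j-1}+B^{j-1}$.
\end{proof}

The next lemma is the main reason that two gradings behave differently from one. A single growth rate can isolate only the slowest of the $L_j$. With two rates, each $L_j$ is the slowest for a suitable weighting.

\begin{lemma}\label{lem:test}
Let $A\subseteq G$ be constant, let $0\leq j\leq s$, and let $W\subseteq(G/A)_c$. Suppose that $\dim\xx W=\xi_j\dim W$ and $\dim\yy W=\zeta_j\dim W$. Then the preimage $B\subseteq G$ of $RW$ is constant, and $B\pc i=A\pc i$ for $i\neq j$.
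\end{lemma}

\begin{proof}
By \eqref{eq:rates}, the points $(\xi_i-1,\zeta_i-1)$ with $i\geq1$ are distinct points on the graph of the strictly convex, decreasing function $\alpha\mapsto-\alpha/(1+D\alpha)$, $\alpha>0$. The point with $i=0$ lies above this graph and strictly to the left of the others. Hence there are $\lambda,\lambda'>0$ such that $\lambda\xi_i+\lambda'\zeta_i$ has a unique minimum at $i=j$. Indeed, use the tangent line if $j\geq1$, and take $\lambda\gg\lambda'$ if $j=0$.

The module $G/A$ is filtered by the $L_i\otimes(U_i/A\pc i)$. We have $\gr_i(\xx W)\supseteq\xx\gr_iW$, and likewise for $\yy$. Lemma~\ref{lem:growth} therefore gives
\[
\lambda\dim\xx W+\lambda'\dim\yy W\ \geq\ \sum_i(\lambda\xi_i+\lambda'\zeta_i)\dim\gr_iW\ \geq\ (\lambda\xi_j+\lambda'\zeta_j)\dim W.
\]
By hypothesis, equality holds throughout. So $\gr_iW=0$ for $i\neq j$. The equality case of Lemma~\ref{lem:growth}, applied to $\xx$ and then to $\yy$, gives $\gr_jW=(L_j)_c\otimes U'$ for some $U'$. Equality also shows that $W$, $\xx W$ and $\yy W$ project isomorphically onto the components of $L_j\otimes U'$ in degrees $c$, $c+(1,0)$ and $c+(0,1)$.

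Now $(L_j)_{\geq c}$ is a tensor product of two linearly presented modules. So it is generated in degree $c$, with relations in degrees $c+(1,0)$ and $c+(0,1)$. The inverse isomorphisms thus extend to a homomorphism from $L_j\otimes U'$ onto $RW$ that is a section of the projection to the $j$th factor. Hence $\gr_j(RW)=L_j\otimes U'$, and the other factors of $RW$ vanish.
\end{proof}

\section{Proof of the Universality Theorem}\label{sec:proof}
We prove a stronger statement, which uses only a presentation and the Hilbert function.

\begin{theorem}\label{thm:recover}
Let $r\in\mathrm U_n$. Let $M$ be a module in $\cV$ with Hilbert function $\eta_r$ and with a free presentation $F_0\gets F_1$ of multiplicities $\beta_0(r)$ and $\beta_1(r)$. Then $r$ is the rank function of $n$ subspaces of a space in $\cV$.
\end{theorem}

\begin{proof}
Let $G$ be the quotient of $F_0$ by the relations in the degrees $(2i,0)$, $1\leq i\leq s$. By Proposition~\ref{prop:table}, we have $M=G/K$, where $K$ is generated at the marks and corners. We will use the corners to determine the structure of $G$, and the marks to produce the subspaces.

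\smallskip
\emph{Step 1: The filtration of $G$.}
For $1\leq i\leq s$, column $2i$ of $G/\xx G$ is a $\kk[y_0,y_1]$-module $T'_i$. It has a presentation $\varphi_i$ with generators of multiplicity $(h_i+1)m_i$ in degree $-1$, and relations of multiplicity $(h_i+2)m_i$ in degree $0$. We have $M_{(2i,h_i)}=0$, and column $2i$ contains no mark or corner. So $G_{(2i,h_i)}=K_{(2i,h_i)}\subseteq\xx G$, and $\varphi_i$ is surjective in degree $h_i$. Its source and target have the same dimension in that degree. Hence $\varphi_i$ is injective in degree $h_i$, and therefore in all lower degrees.

It follows that $\dim(T'_i)_b=(h_i-b)m_i$ for $-1\leq b\leq h_i$. It also follows that the second Koszul homology of $T'_i$ vanishes in degrees $\leq h_i$; that is, $T'_i$ has no socle in degrees $\leq h_i-2$. Put $U_i=(T'_i)_{h_i-1}$. The natural map $T'_i\to T_i\otimes U_i$ is then injective, and by the dimension count it is an isomorphism.

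Put $U_0=G_{(0,0)}$, and let $G^j\subseteq G$ be generated by the columns $\leq2j$. Filter the presentation of $G$ in the same way. Its factors are $R\otimes U_0\gets0$ and the maps $\kk[x_0,x_1](-2i)\otimes\varphi_i$, which are all injective in the rows $\leq z$. So in these rows
\[
G^j/G^{j-1}\cong L_j\otimes U_j,\qquad\dim U_j=m_j\qquad(0\leq j\leq s),
\]
and the results of \S\ref{sec:rigidity} apply to $G$. By Proposition~\ref{prop:table}(3),
\begin{equation}\label{eq:K}
\dim K_d=\sum_{j}\mu_j(d)\dim(L_j)_d\qquad\text{for }d\leq(z-1,z-1).
\end{equation}

\smallskip
\emph{Step 2: The relations at the marks.}
For a mark $c$, let $A(c)$ be the submodule $RK_c$, restricted to $[c,(z,z)]$. We claim that $A(c)$ is constant, with $\dim A(c)\pc j=\mu_j(c)$ for all $j$.

By \eqref{eq:order}, the marks below $c$ form a chain. Let $c^-$ be the largest of them, and assume the claim for $c^-$ by induction. If there is none, put $A(c^-)=0$ and $\mu_j(c^-)=0$. By the definition of the $\mu_j$, the difference $\mu_j(c)-\mu_j(c^-)$ vanishes for all but one $j$, namely $j=w_t$ if $c=c'_t$, and $j=0$ otherwise. No corner is $\leq(z-1,z-1)$, and the marks have even coordinates. Hence $K_{c+(1,0)}=\xx K_c$ and $K_{c+(0,1)}=\yy K_c$. By \eqref{eq:K}, the space $W=K_c/A(c^-)_c$ satisfies the hypothesis of Lemma~\ref{lem:test} for this $j$. The claim follows.

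Let $d$ be the least upper bound of a nonempty set of marks. By Lemma~\ref{lem:lattice}, the sum $\sum_{c\leq d}A(c)$ is constant on $[d,(z,z)]$, and its component of degree $d$ is $K_d$. For $i\geq1$, each $A(c)\pc i$ is $0$ or $U_i$, so the $i$th subspace of the sum has dimension $\mu_i(d)$. Comparison with \eqref{eq:K} now gives
\begin{equation}\label{eq:sums}
\dim\sum_{c\leq d}A(c)\pc0=\mu_0(d).
\end{equation}
Set $S_t=A(c'_t)\pc0$ and $\Delta=A(c_*)\pc0$. Then $S_t\supseteq A(c_t)\pc0$ and $\dim\Delta=m_s$. For outer $t$ we have $\dim S_t=m_{w_t}$. For inner $t$ we have $S_t\supseteq\Delta$ and $\dim S_t=m_s+m_{w_t}$.

\smallskip
\emph{Step 3: Equal letters give equal subspaces.}
Restrict to the rectangle $[(z-1,z-1),(z,z)]$. For $1\leq i\leq s$, put
\[
B_i=\bigcap_{w_t=i}A(c'_t),\qquad V_i=\bigcap_{w_t=i}S_t .
\]
By Lemma~\ref{lem:lattice}, $B_i$ is constant, with $B_i\pc i=U_i$ and $B_i\pc0=V_i$. By the same lemma,
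\[
G\Big/\sum_iB_i\ \cong\ R\otimes Q,\qquad\text{where }Q=U_0\Big/\sum_iV_i.
\]

We show that $Q=0$. We have $M_{(z,0)}=0$, and the only mark or corner $\leq(z,0)$ is $(z,-1)$. So $G_{(z,0)}=\yy G_{(z,-1)}$. Since $G$ is generated in the rows $\leq0$, column $z$ of $G$ is generated over $\kk[y_0,y_1]$ in row $-1$. In rows $z-1$ and $z$, this column is therefore a quotient of a Kronecker module $P\otimes U$ with $g(P)=1+1/(z+1)$. The same part of $R\otimes Q$ has the form $P'\otimes U''$ with $g(P')=1+1/z$. By Lemma~\ref{lem:growth} the surjection onto it is zero, so $Q=0$.

Each letter $i$ occupies one outer position, so $\dim V_i\leq m_i$. But the $V_i$ span $U_0$, which has dimension $\sum_{i\geq1}m_i$. Hence $\dim V_i=m_i$, and $S_t=V_{w_t}$ for every outer $t$.

Now apply \eqref{eq:sums} to the least upper bound of $c_*,c'_1,\dots,c'_n$, and to that of $c_*,c'_\ell$. Neither lies above a mark $c_t$ with $t$ inner. We obtain
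\[
\dim(\Delta+V_1+\dots+V_n)=m_s+m_1+\dots+m_n,\qquad\dim(\Delta+V_s)=2m_s.
\]
Thus $\Delta\cap V_i=0$ for all $i$. For inner $t$, the inclusion $\Delta+V_{w_t}\subseteq S_t$ is then an equality, since the dimensions agree.

\smallskip
\emph{Step 4: The arrangement.}
Given $J\subseteq[n]$, choose a block of inner positions with letters $J\cup\{s\}$, and let $d$ be the least upper bound of its marks. The marks $\leq d$ are $c_*$ and those of the block. By \eqref{eq:sums} and Step 3,
\[
\dim\Bigl(\Delta+V_s+\sum_{i\in J}V_i\Bigr)=\mu_0(d)=2m_s+r(J).
\]
So the images of $V_1,\dots,V_n$ in $U_0/(\Delta+V_s)$ have rank function $r$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Part (1) follows from Proposition~\ref{prop:table} and from Theorem~\ref{thm:recover} in case (I). Part (2) follows by scaling.

In (3), one implication follows from (2) by continuity. For the other, suppose that $\beta(M_\nu)/N_\nu\to\beta(r)$, with all the tables supported in one finite set. The $M_\nu$ and their minimal presentations define a module and a presentation in the category (II), and these satisfy the hypotheses of Theorem~\ref{thm:recover}. The resulting subobjects are represented by sequences of subspaces. If $r_\nu$ are their rank functions, then $r=\lim_\omega r_\nu/N_\nu$, so $r\in\overline{\LL}_n(\kk)$.
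\end{proof}

\section{Undecidability and dependence on the field}\label{sec:consequences}
The cone $\LL_n(\kk)$ depends only on the characteristic of $\kk$. Indeed, by the Nullstellensatz, a rank function over $\kk$ also occurs over a finite extension of the prime field, and restriction of scalars multiplies it by the degree of that extension.

We use two theorems of K\"uhne and Yashfe. In both, the input is an integer $n$ and the rank function $r$ of a matroid on $[n]$.
\begin{itemize}
\item For every field $\kk$, it is undecidable whether $r\in\LL_n(\kk)$ \cite[Theorem~1.3]{KY1}.
\item For $\kk$ of characteristic zero, it is undecidable whether $r\in\overline{\LL}_n(\kk)$ \cite[Theorem~1.4 and its proof]{KY2}.
\end{itemize}

\begin{proof}[Proof of Corollary~\ref{cor:main}]
For $R$, parts (1) and (2) follow from these theorems and Theorem~\ref{thm:main}.

Let $R'$ be the Cox ring of $\PP^{n_1}\times\PP^{n_2}\times\cdots$, and regard $\beta(r)$ as a table for $R'$ by setting any further degrees equal to zero. We may assume that $\kk$ is infinite. If $\beta(r)$ is a Betti table over $R$, then it is one over the polynomial extension $R'$. Conversely, suppose that $\beta(r)=\beta(M')$ for a nonzero $R'$-module $M'$. The resolution of $M'$ involves only the variables of the first two factors, so we may discard the others. The Hilbert series of $M'$ is then a Laurent polynomial divided by $(1-t_1)^{n_1-1}(1-t_2)^{n_2-1}$. So each row of $M'$ has Krull dimension $\leq n_1-1$, and each column has Krull dimension $\leq n_2-1$. Since $M'$ is finitely generated, $n_1-1$ general forms of degree $(1,0)$ and $n_2-1$ general forms of degree $(0,1)$ cut it down to finite length. Its projective dimension is at most $4$, so its depth is at least $n_1+n_2-2$, and these forms are a regular sequence on $M'$. The quotient is an $R$-module with Betti table $\beta(r)$. This completes (1).

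For (3) we use Lazarson's matroids \cite{L}. Given fields $\kk$ and $\kk'$ of different characteristics, let $p$ be a prime that is the characteristic of exactly one of them. Let $r$ be the rank function of the lines in $\kk^{p+1}$ spanned by the basis vectors $e_i$, by $e=\sum e_i$, and by the vectors $e-e_i$. Suppose that $r\in\overline{\LL}_n(\kk')$. Then $r$ is realized by spaces $E_i,E,E'_i$ in a category of type (II) over $\kk'$. The rank conditions show that $E\subseteq\bigoplus E_i$ projects isomorphically onto each summand, so we may identify $E_i$ with $e_i\otimes E$. They also force
\[
E'_i=(E+E_i)\cap\sum_{j\neq i}E_j=(e-e_i)\otimes E.
\]
So the vectors $e-e_i$ have the same rank over $\kk$ and $\kk'$. This is false, because their determinant is $\pm p$. By Theorem~\ref{thm:main}, $\beta(r)$ lies in the cone for $\kk$ and not in the closed cone for $\kk'$.
\end{proof}

\begin{remark}[Inequalities]\label{rmk:inequalities}
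By listing the arrangements over the prime field, one can enumerate the points of all the cones $\LL_n(\kk)$. If $\BB(R)$ were cut out, among rational tables, by a recursively enumerable list of rational linear inequalities, then one could also enumerate the rational points outside these cones, and membership would be decidable. So no such list exists. The same argument applies to the cones of Theorem~\ref{thm:toric}.
\end{remark}

\begin{remark}[Weighted gradings]
Give the $x_i$ weight $p$ and the $y_i$ weight $q$, where $p$ and $q$ are coprime and exceed the width and height of the support of $\beta(r)$. Consider a $\ZZ$-graded resolution whose table is the image of a multiple of $\beta(r)$. Each generator comes from a unique bidegree. If two of these bidegrees differ by $(a,b)$, then a monomial in the corresponding matrix entry has bidegree $(a+tq,b-tp)\geq0$ for some $t\in\ZZ$, which forces $t=0$. The resolution is therefore bigraded. So membership is also undecidable for positive $\ZZ$-gradings on four variables, when the weights are part of the input.
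\end{remark}

\begin{remark}[Bounded degrees]
The recent preprint \cite{LRC} shows that the closed cone of rank functions is not semialgebraic for $n\geq20$. Granting this, Theorem~\ref{thm:main}(3) gives a finite set of degrees in which $\overline{\BB}(R)$ is not semialgebraic, and in particular not polyhedral. Nothing else in this paper depends on \cite{LRC}.
\end{remark}

\section*{\underline{Part II: Complexes and Cohomology Tables}}

\section{A counterexample to duality}\label{sec:duality}
Write $[i,d]$ for the table with a single $1$ in position $(i,d)$. For $d<d'$, we call $[i,d]+[i+1,d']$ a \defi{pair}. It is the table of a complex $C(-d)\gets C(-d')$ given by a monomial, so it lies in $\BB^1(C)$. The description of such cones by matchings is due to Ford and Levinson \cite{FL}, in the setting of Grassmannians.

We need the following case of \cite[Theorems~0.1 and~2.3, and \S4]{EE}: the Betti table of a graded module of finite length in two variables, paired with the cohomology table of any object of $\Db(\PP^1)$, is the table of a generically exact complex over $\kk[t]$, and hence is a sum of pairs.

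\begin{proof}[Proof of Theorem~\ref{thm:duality}]
Write $o=(0,0)$ and $v=v'+v''$, where
\begin{align*}
v'&=[0,(-1,0)]+[2,(1,0)],\\
v''&=3[0,(0,-2)]+4[1,(0,-1)]+4[1,(0,1)]+3[2,(0,2)].
\end{align*}
Then $v'+2[1,o]$ is the table of a Koszul complex on $x_0,x_1$. Moreover,
\begin{align*}
v''+2[0,o]&=2\bigl([0,o]+2[1,(0,1)]+[2,(0,2)]\bigr)\\
&\qquad+\bigl(3[0,(0,-2)]+4[1,(0,-1)]+[2,(0,2)]\bigr),\\
v''+2[2,o]&=2\bigl([0,(0,-2)]+2[1,(0,-1)]+[2,o]\bigr)\\
&\qquad+\bigl([0,(0,-2)]+4[1,(0,1)]+3[2,(0,2)]\bigr).
\end{align*}
Up to twist, the tables in parentheses are those of the $\kk[y_0,y_1]$-modules $\kk$, $\kk[y_0,y_1]/(y_0,y_1)^3$, and the dual of the latter.

Fix $\cE$, and put $g_q=h^q(\cE)$. Let $\cE'$ and $\cE''$ be its derived pushforwards to the two factors. Pairing with $\cE'$ shows that
\begin{equation}\label{eq:row}
v'\cdot\gamma(\cE)+\sum_q2g_q[1-q,o]
\end{equation}
is a sum of pairs. Suppose that $\lambda_q$ copies of $[1-q,o]$ are paired with $[-q,(-1,0)]$. The remaining $\lambda'_q=2g_q-\lambda_q$ copies are paired with $[2-q,(1,0)]$.

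The complex $\cE''$ is a sum of shifts of line bundles and torsion sheaves. So we may write $\cE''=\bigoplus\cE''_q$, where the hypercohomology of $\cE''_q$ is concentrated in degree $q$. Pair $\cE''_q$ with $v''+2[0,o]$ and with $v''+2[2,o]$, and average with weights $\lambda_q/2g_q$ and $\lambda'_q/2g_q$. (Use any weights if $g_q=0$.) Summing over $q$ expresses
\begin{equation}\label{eq:column}
v''\cdot\gamma(\cE)+\sum_q\bigl(\lambda_q[-q,o]+\lambda'_q[2-q,o]\bigr)
\end{equation}
as a nonnegative rational combination of pairs. The degree $o$ occurs only at the bottom of the first Koszul table and at the top of the second. So the term $\lambda_q[-q,o]$ is paired with entries $[1-q,(0,b)]$ with $b>0$, and the term $\lambda'_q[2-q,o]$ with entries $[1-q,(0,b)]$ with $b<0$.

Now add \eqref{eq:row} and \eqref{eq:column}, delete the entries of degree $o$, and pair their partners with each other. The multiplicities agree, and the new pairs are
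\[
[-q,(-1,0)]+[1-q,(0,b)]\quad(b>0),\qquad[1-q,(0,b)]+[2-q,(1,0)]\quad(b<0).
\]
Thus $v\cdot\gamma(\cE)\in\BB^1(C)$.

Next suppose that $\FF$ is a minimal complex with irrelevant homology and with $\beta(\FF)=Nv$, where $N>0$. The generators in the rows $\leq0$ span a subcomplex
\[
\FF'=\bigl[R(1,0)^N\oplus R(0,2)^{3N}\gets R(0,1)^{4N}\gets R(-1,0)^N\bigr].
\]
The terms of $\FF/\FF'$ are sums of modules $R(0,b)$, and $\cO(-1,b)$ has no cohomology. Since $\widetilde\FF$ is exact, it follows that $\widetilde{\FF}'(-1,0)$ has no hypercohomology. But there is no nonzero map $R(0,1)\to R(1,0)$. So $R(1,0)^N$ is a direct summand of the complex $\FF'$, and it contributes $h^0(\cO^N)=N$. This is a contradiction.

The same argument applies to a sequence of complexes with $\beta(\FF)=Nv+o(N)$, supported in a fixed finite set. The hypercohomology of $\widetilde{\FF}'(-1,0)$ then has dimension $o(N)$. Only $o(N)$ generators of $\FF'$ can map to, or receive a map from, the summand $R(1,0)^{N+o(N)}$ of $\FF'_0$, and the degrees of these maps are bounded. So $R(1,0)^{N-o(N)}$ splits off from $\FF'$, which is again a contradiction.
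\end{proof}

\section{Universality on other toric varieties}\label{sec:toric}
For $k\geq1$, let $X_k$ be the toric variety with Cox ring $R[u_0,\dots,u_k,v_0,\dots,v_k]$, graded by
\[
\deg x_i=(1,0,0),\quad\deg y_i=(0,1,0),\quad\deg u_i=(-1,0,1),\quad\deg v_i=(0,-1,1),
\]
and with irrelevant ideal $(x_0,x_1,y_0,y_1)\cap(u_0,\dots,u_k)\cap(v_0,\dots,v_k)$. It is a $\PP^3$-bundle over $\PP^k\times\PP^k$, and it is the quotient of $(\mathbb A^4\setminus0)\times(\mathbb A^{k+1}\setminus0)^2$ by a free action of $\mathbb G_m^3$. We take $X=X_1$ and $Y=X_3\times\PP^1$.

\begin{proof}[Proof of Theorem~\ref{thm:toric}]
Let $\beta_X(r)$ be the table $\beta(r)$, placed in the degrees $\ZZ^2\times0$. A minimal complex with generators in these degrees is extended from a complex $\FF$ over $R$. It has irrelevant homology exactly when $\FF$ has homology of finite length. If its table is a multiple of $\beta_X(r)$, then $\FF$ lies in homological degrees $0,\dots,4$, so such an $\FF$ is a resolution by the acyclicity lemma \cite{PS}. The first equivalence now follows from Theorem~\ref{thm:main}.

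We turn to $Y$. Given an arrangement $E$, let $\varphi\colon F_1\to F_0$ be the minimal presentation of $M(E)$. It induces a surjection $\widetilde F_1\to\widetilde F_0$ of vector bundles on $X_3$. With coordinates $t_0,t_1$ on $\PP^1$, define the vector bundle
\[
\cE=\ker\Bigl((t_0\varphi,\,t_1\varphi)\colon\widetilde F_1^{\,2}\boxtimes\cO(-1)\to\widetilde F_0\boxtimes\cO\Bigr).
\]
Let $\pi\colon Y\to X_3$ be the projection, and put $\cA_j=R\pi_*(\cE\otimes\cO_{\PP^1}(j))[1]$. This is the cone of the tensor product of $\widetilde\varphi$ with the linear map $H^*(\cO(j-1))^2\to H^*(\cO(j))$. So it is a sum of shifts of $\widetilde F_0$, $\widetilde F_1$ and $\operatorname{cone}(\widetilde\varphi)$, with multiplicities that depend only on $j$. In particular,
\[
\cA_{-1}=\widetilde F_1^{\,2},\qquad\cA_0=\widetilde F_0,\qquad\cA_1=\operatorname{cone}(\widetilde\varphi)^2 .
\]

For any bounded free complex $\FF$ over $R$, the K\"unneth formula gives
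\begin{equation}\label{eq:kunneth}
\bigoplus_{\alpha\in\ZZ^3}H^*(X_3,\widetilde\FF(\alpha))=H^*(\mathbb A^4\setminus0,\FF)\otimes H^*(\mathbb A^4\setminus0,\cO)^{\otimes2}.
\end{equation}
For $\FF=\operatorname{cone}(\varphi)$, the first factor consists of $\ker\varphi$ in degree $-1$, of $M(E)$ in degree $0$, and of the kernel of the surjection $H^3(F_1)\to H^3(F_0)$ in degree $2$. Their Hilbert functions are linear in $r$ by Proposition~\ref{prop:table}. So $\gamma(\cE)$ is a linear function of $r$, which we call $\gamma_Y(r)$. By construction, $r\in\LL_n(\kk)$ implies $\gamma_Y(r)\in\Cvb(Y)\subseteq\mathrm C^0(Y)$.

Conversely, suppose that $\cE'\in\Db(Y)$ has table $N\gamma_Y(r)$ with $N>0$. Define $\cA'_j$ from $\cE'$ as above, and consider the $R$-modules
\[
H^q_*(\cA'_j)=\bigoplus_{d\in\ZZ^2}H^q(X_3,\cA'_j(d,0)).
\]
Their Hilbert functions are entries of the table. By \eqref{eq:kunneth}, for $j=-1,0$ they vanish when $q<0$ and when $q=1,2$. The Koszul complex on $x_0,x_1,y_0,y_1$ is exact on $X_3$. So there is a spectral sequence that converges to zero and has second page $\Tor_p^R(H^q_*(\cA'_j),\kk)$. The term $\Tor_1(H^0_*)$ can cancel only against $\Tor_3(H^1_*)$ and $\Tor_4(H^2_*)$, so it vanishes for $j=-1,0$.

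The modules $H^0_*(\cA'_{-1})$ and $H^0_*(\cA'_0)$ are bounded below, so they are free. Their Hilbert functions show that their multiplicities are $2N\beta_1(r)$ and $N\beta_0(r)$. The Euler sequence on $\PP^1$ gives an exact sequence
\[
H^0_*(\cA'_{-1})\to H^0_*(\cA'_0)^2\to H^0_*(\cA'_1)\to H^1_*(\cA'_{-1})=0,
\]
and $H^0_*(\cA'_1)$ has Hilbert function $2N\eta_r$ by \eqref{eq:kunneth}. Theorem~\ref{thm:recover} shows that $2Nr$ is a rank function, so $r\in\LL_n(\kk)$. Undecidability follows from \cite[Theorem~1.3]{KY1}.
\end{proof}

\end{document}
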